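\documentclass{amsart}
\usepackage{amsmath,amssymb}

\title[End invariants and strong convergence]{End invariants and strong convergence on boundaries of deformation spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\def\HH{\mathbf{H}}
\def\T{\mathcal{T}}
\def\E{\mathcal{E}}
\def\cC{\mathcal{C}}
\def\cN{\mathcal{N}}
\def\Mod{\mathrm{Mod}}
\def\ra{\rightsquigarrow}

\keywords{Kleinian group, deformation space, end invariant, strong convergence}
\begin{document}

\begin{abstract}
Let $M$ be a compact hyperbolisable 3-manifold, whose boundary may be compressible. By work of Ohshika and Namazi-Souto, every admissible system of end invariants on $M$ is realised by the limit of some sequence of geometrically finite groups. We shall determine all the sequences which converge strongly to this limit: they are exactly those whose end invariants, for suitable markings, converge to the given ones. Thus the classification of Kleinian groups by end invariants is a homeomorphism for the strong topology. This was known when the boundary is incompressible, and for geometrically finite groups. As a consequence, every non-elementary finitely generated Kleinian group, with or without torsion, is the endpoint of a strongly continuous path of quasi-conformal deformations of a minimally parabolic geometrically finite group.
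\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a non-elementary, torsion-free, geometrically finite Kleinian group of infinite covolume. We assume that $G$ is minimally parabolic, i.e., that each parabolic element lies in an abelian subgroup of rank two. Let $M$ be the compact oriented 3-manifold with interior $\HH^3/G$, let $\partial_0M$ be the union of its non-torus boundary components, and let $\T$ be the Teichm\"uller space of $\partial_0M$. The Ahlfors-Bers map sends $\T$ onto the space $QH(G)$ of quasi-conformal deformations. This is an open subset of the space $AH(G)$ of conjugacy classes of faithful discrete representations. A basic problem is to understand what becomes of this parametrisation on the boundary of $QH(G)$.

Ohshika \cite{Oh1} considered the case when $G$ has no parabolic elements and each boundary component is given either a conformal structure or a maximal and connected measured lamination in the Masur domain. Under the natural restrictions for $I$-bundles, he showed that a sequence in $\T$ degenerating to these data has a subsequence whose image converges algebraically. The limit has the prescribed conformal structures and leaves the laminations unrealised. Ohshika \cite{Oh2} and Namazi-Souto \cite{NS} went on to realise every admissible system of end invariants by the limit of a suitably chosen sequence, which settled the density conjecture. Kim-Lecuire-Ohshika \cite{KLO} gave a general sufficient condition for a convergent subsequence to exist. These theorems do not tell which sequences converge to a given group.

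For the algebraic topology the answer is complicated even for surface groups; see \cite{BBCM2, BBCL}. For the strong topology, Anderson-Lecuire \cite{AL}, following a picture proposed by Thurston, proved that end invariants give a homeomorphism when $\partial M$ is incompressible. Recently Dular \cite{Du} proved the corresponding statement for compressible boundary within the class of geometrically finite groups. The remaining case is that of geometrically infinite groups with compressible boundary, which is the setting of \cite{Oh1}. We shall prove the statement with no restriction on the manifold, the limit or the sequence.

An \emph{end invariant} $\nu$ on $M$ consists of a multicurve $P$ on $\partial_0M$, possibly empty, and the following data on the components $Y$ of $\partial_0M\setminus P$, which we call \emph{pieces}. Each piece is either \emph{finite}, and carries a marked hyperbolic structure $\nu_Y$ of finite area, or \emph{degenerate}, and carries a minimal filling geodesic lamination $\lambda_Y$. Let $\E(M)$ be the set of end invariants of complete hyperbolic structures on the interior of $M$; it is described in Theorem \ref{known}, and it contains $\T$. Each $\nu\in\E(M)$ determines a point $\rho_\nu\in AH(G)$.

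For a closed curve $\gamma$ on $\partial_0M$, let $\ell_\nu(\gamma)$ be the infimum of its length in $\nu_Y$ if it is homotopic into a finite piece $Y$, and $\infty$ otherwise. Let $B(\nu)$ be the geodesic lamination formed by the $\lambda_Y$, the boundary curves of the finite pieces, and a shortest pants decomposition of each finite piece.

\begin{dfn}\label{conv}
We write $\nu_n\to\nu$ when the following hold.
\begin{enumerate}
\item[(a)] For every closed curve $\gamma$ in a finite piece of $\nu$, peripheral or not, $\ell_{\nu_n}(\gamma)\to\ell_\nu(\gamma)$.
\item[(b)] For every degenerate piece $Y$ of $\nu$, each Hausdorff limit of a subsequence of $\{B(\nu_n)\}$ contains $\lambda_Y$.
\end{enumerate}
\end{dfn}

Our main theorem reads as follows.

\begin{thm}\label{main}
Let $\nu\in\E(M)$. A sequence $\{\rho_n\}$ in $AH(G)$ converges strongly to $\rho_\nu$ if and only if, for all large $n$, we can write $\rho_n=\rho_{\nu_n}$ with $\nu_n\in\E(M)$ and $\nu_n\to\nu$.
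\end{thm}

Let $SH(G)$ denote $AH(G)$ with the strong topology, and $\Mod_0(M)$ the group of isotopy classes of orientation-preserving homeomorphisms of $M$ homotopic to the identity. Call a subset of $\E(M)$ closed if it is closed under the convergence above. Then the theorem implies that $\nu\mapsto\rho_\nu$ induces a homeomorphism from $\E(M)/\Mod_0(M)$ onto an open subset of $SH(G)$. There are two further consequences.

\begin{cor}\label{path}
Let $\Gamma$ be a non-elementary finitely generated Kleinian group, possibly with torsion. Then there is a strongly continuous path of faithful discrete representations $\rho_t:\Gamma\to PSL_2\mathbf{C}$, $0\le t\le1$, such that $\rho_1$ is the inclusion and the $\rho_t$ with $t<1$ are quasi-conformal deformations of one minimally parabolic geometrically finite representation.
\end{cor}

\begin{cor}\label{local}
The space $SH(G)$ is locally connected. The space $AH(G)$ is locally connected at every point which is minimally parabolic or has empty domain of discontinuity.
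\end{cor}

For incompressible boundary, the first assertion is in \cite{AL}, and the second, at minimally parabolic points, is Theorem 1.1 of \cite{BBCM1}.

\begin{rem}
\begin{enumerate}
\item Convergence in the Thurston compactification to a maximal and connected lamination implies (b); see the proof of Proposition 5.1 in \cite{Oh1}. Hence the sequences used there converge strongly, without passing to a subsequence, to the group with the given ending laminations.
\item In (b), a boundary curve of $Y$ need not be short on the conformal boundary, and $\lambda_Y$ need not be visible in the Thurston limit.
\item We use the density theorem and do not reprove it. We also do not characterise the sequences which converge algebraically but not strongly.
\end{enumerate}
\end{rem}

The proof runs as follows. We first show that a strongly convergent sequence has convergent end invariants. By the density theorem, this gives one sequence in $\T$ tending to $\nu$ whose groups tend to $\rho_\nu$. We join any other sequence tending to $\nu$ to this one by paths which also tend to $\nu$. The use of such paths together with the ending lamination theorem goes back to \cite[\S4]{BBCM1} and \cite{AL}. Here we stop each path at the first moment when a fixed compact core of the limit manifold ceases to embed almost isometrically. The stopped sequence is bounded by construction, so no compactness theorem is needed. Moreover, the embedded core allows us to apply Canary's branched covering construction \cite{Ca2} uniformly along the sequence. This makes the boundary incompressible, at the cost of variable curvature. The estimates needed in variable curvature are proved in \S3. They show that the stopped sequence converges to $\rho_\nu$ after all, so that the paths are never stopped.

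\section{Preliminaries}
We write $N_\rho=\HH^3/\rho(G)$. A sequence converges \emph{strongly} if, after conjugation, it converges algebraically and the images converge geometrically to the image of the limit. Equivalently, there are \emph{approximate isometries}: embeddings $\phi_n$ into $N_{\rho_n}$ of compact sets exhausting $N_\rho$, which induce $\rho_n\rho^{-1}$ and pull the metrics back to metrics converging smoothly to that of $N_\rho$. The strong topology is metrisable.

A compact core $K$ of a hyperbolic 3-manifold $N$ is \emph{standard} if $N\setminus K$ is a product $\partial K\times(0,\infty)$. Standard cores exist by the tameness theorem \cite{Ag, CG}. A \emph{marking} of $N$ is an isotopy class of orientation-preserving embeddings $f:M\to N$ onto a standard core. Through the product structure, the rank-one cusps, the conformal boundary and the ending laminations of a marked manifold define an element of $\E(M)$. We say that marked manifolds $(N_n,f_n)$ \emph{converge} to $(N,f)$ if there are approximate isometries $\phi_n$ with $\phi_nf$ isotopic to $f_n$.

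The points $x\in\T$ correspond bijectively to the marked minimally parabolic geometrically finite manifolds $(N_x,f_x)$. When $x'$ is close to $x$, there is a diffeomorphism $N_x\to N_{x'}$ respecting the markings which changes the metric by a uniformly small amount in the $C^2$ norm (see \cite[Appendix B]{Mc}).

We shall use the following three known theorems.

\begin{thm}\label{known}
\begin{enumerate}
\item Two marked manifolds with the same end invariant are related by an orientation-preserving isometry which respects the markings up to homotopy \cite{Mi2, BCM, Bw1}.
\item An end invariant lies in $\E(M)$ if and only if the following hold \cite{Ca2, Oh2, NS}. The multicurve $P$ and the boundary tori make $M$ a pared manifold. Each $\lambda_Y$ supports a measured lamination in the Masur domain of $Y$. If $(M,P)$ is an $I$-bundle without finite pieces, the laminations are not the preimage of one lamination on the base.
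\item Every point of $AH(G)$ is a strong limit of minimally parabolic geometrically finite representations. (See \cite{Oh2} and \cite[Corollary 12.3]{NS}, and \cite{Ab2, Du} for opening the rank-one cusps of a geometrically finite group.)
\end{enumerate}
\end{thm}

\begin{thm}[{Namazi-Souto \cite[Theorem 1.4]{NS}; see also \cite{Oh2}}]\label{nonreal}
Let $Y$ be a degenerate piece of $\nu\in\E(M)$, and suppose that $\rho\in AH(G)$ makes every curve of $P$ parabolic. Suppose that no pleated surface in the homotopy class of maps $Y\to N_\rho$ given by $\rho$ realises $\lambda_Y$. Then this class contains a homeomorphism onto a free side of a relative compact core, which faces a geometrically infinite end whose ending lamination is the image of $\lambda_Y$.
\end{thm}

\begin{thm}\label{limitset}
An algebraically convergent sequence of faithful discrete representations of $G$ converges strongly if and only if the limit sets converge, in the Hausdorff topology, to the limit set of the algebraic limit.
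\end{thm}

Here the necessity is due to Bowditch \cite{Bw2}. The sufficiency is due to J{\o}rgensen-Marden \cite{JM} when the limit has non-empty domain of discontinuity, and follows from tameness and Canary \cite{Ca3} otherwise.

We realise laminations and pieces geodesically in an auxiliary hyperbolic metric. Let $\lambda$ be a minimal filling lamination in $Y$. We write $L_n\ra\lambda$ if every Hausdorff limit of a subsequence of $\{L_n\}$ contains $\lambda$. A simple geodesic meeting the interior of $Y$ meets a fixed compact subset of this interior. A lamination meeting the interior of $Y$ either crosses $\lambda$ or contains it. These two facts give the following principle.

\medskip\noindent
$(\dagger)$ \emph{Let $L_n$ and $L'_n$ meet the interior of $Y$. Suppose that their Hausdorff limits do not cross, or that they are multicurves with bounded intersection number. Then $L_n\ra\lambda$ if and only if $L_n'\ra\lambda$.}
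\medskip

For multicurves, $L_n\ra\lambda$ means that the subsurface projections of $L_n$ converge to $\lambda$ in the Gromov boundary of the curve graph of $Y$ \cite{Kl, Ham}. We denote the distance between projections by $d_Y$. Note that $B(\nu')$ meets the interior of $Y$ for every end invariant $\nu'$, and that its closed leaves have $\nu'$-length at most the Bers constant $L_0$.

\begin{lem}\label{surface}
Let $\nu\in\E(M)$.
\begin{enumerate}
\item A sequence in $\T$ has at most one limit in $\E(M)$.
\item Let $\nu_n\in\E(M)$, and let $x_{n,k}\in\T$ converge to $\nu_n$ as $k\to\infty$. If $k(n)$ grows fast enough, then $\nu_n\to\nu$ if and only if $x_{n,k(n)}\to\nu$.
\item If $x_n,x'_n\in\T$ both converge to $\nu$, there are paths in $\T$ from $x'_n$ to $x_n$ such that any sequence formed by choosing one point on each path converges to $\nu$.
\end{enumerate}
\end{lem}
\begin{proof}
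(1) Let $x_n\to\nu$. A closed curve which is not homotopic into $P$ or into a finite piece crosses the boundary of a finite piece or some $\lambda_Y$. By the collar lemma its length tends to $\infty$. Hence the finite pieces and their structures are determined by the sequence. An ending lamination of a second limit meets the interior of some degenerate piece $Y$ of $\nu$ and cannot cross $\lambda_Y$, so it equals $\lambda_Y$. By symmetry the two limits agree.

(2) By what we have just seen, $\ell_{x_{n,k}}(\gamma)\to\ell_{\nu_n}(\gamma)$ in $[0,\infty]$, unless $\gamma$ is homotopic to a power of a curve of the multicurve of $\nu_n$ which borders no finite piece. Enumerate the closed curves in the finite pieces of $\nu$. Take $k(n)$ so large that, for the first $n$ of them with those exceptions, the two lengths are $1/n$-close in a fixed metric on $[0,\infty]$. Suppose that one of the two sequences satisfies (a). Then a closed curve filling a finite piece of $\nu$ has finite $\nu_n$-length for large $n$, so that this piece lies in a finite piece of $\nu_n$. Hence no exception occurs, and the other sequence satisfies (a).

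For a degenerate piece $Y$ of $\nu$, choose a component $\beta_n$ of $B(\nu_n)$ meeting the interior of $Y$. If $\beta_n$ is an ending lamination, take $k(n)$ so large that it lies within $1/n$ of $B(x_{n,k(n)})$. Otherwise take $k(n)$ so large that its length in $x_{n,k(n)}$ is at most $L_0+1$. By $(\dagger)$, condition (b) for either sequence is equivalent to $\beta_n\ra\lambda_Y$.

(3) Let $P_0$ consist of the curves of $P$ bordering finite pieces, let $Q_0$ be a pants decomposition of the finite pieces, and let $Z$ be the complement of $P_0$ and the finite pieces. For large $n$, both $B(x_n)$ and $B(x_n')$ contain $P_0$, so they restrict to pants decompositions of $Z$. Join these by a hierarchy path in the pants graph of $Z$. The projection of this path to the curve graph of each degenerate piece $Y$ stays within a bounded distance of a geodesic joining the projections of its endpoints \cite{MM}. Hence $Q_n\ra\lambda_Y$ for any choice of vertices $Q_n$ on these paths.

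For a vertex $Q$, consider the set of points of $\T$ at which the curves of $P_0$ are shorter than $\eta_n$, the Fenchel-Nielsen coordinates along $Q_0$ are within $\eta_n$ of those of $\nu$, and the curves of $Q$ are shorter than $L_1$. This is a box in Fenchel-Nielsen coordinates. If the constant $L_1$ is large, boxes of adjacent vertices intersect. For suitable $\eta_n\to0$, the union of the boxes is therefore a path-connected set containing $x_n$ and $x'_n$. Points of these unions satisfy (a) by construction and (b) by $(\dagger)$.
\end{proof}

\section{Some results of Thurston and Minsky in variable curvature}
In this section $S$ is a closed surface of genus at least $2$, and $X$ is a complete Riemannian manifold with sectional curvatures in $[-\kappa,-1]$ whose fundamental group is identified with $\pi_1(S)$. We write $\ell_X(\gamma)$ for the infimum of the lengths of loops in the class $\gamma$. A quantity is called bounded when it has a bound depending only on $S$, $\kappa$ and the constants in the hypotheses. In constant curvature, Propositions \ref{efficiency} and \ref{projection} are due to Minsky \cite{Mi1}, who used Thurston's efficiency of pleated surfaces \cite{Th1}. Lipschitz substitutes for pleated surfaces are also used by Bowditch \cite{Bw1}.

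In any complete manifold with this pinching, a lower bound for the injectivity radius at a point gives one at all points within a bounded distance. Combined with the Margulis lemma, this yields the following.

\medskip\noindent
$(*)$ \emph{A $\pi_1$-injective $1$-Lipschitz map from a finite-area hyperbolic surface of given type sends the $\eta$-thick part into the $\epsilon$-thick part, where $\epsilon>0$ depends only on $\eta$, $\kappa$ and the type.}
\medskip

Indeed, at a thick point there are two loops of bounded length generating a non-abelian free group.

For horoballs with distinct centres, $d(H,H')$ denotes the signed distance along the geodesic joining the centres.

\begin{lem}\label{polygon}
Let $H_1,\dots,H_k$ be horoballs at the vertices of an ideal polygon in $\HH^2$, in cyclic order, and $H'_1,\dots,H_k'$ horoballs in $\tilde X$ with distinct centres. Suppose that $d(H'_i,H'_j)\le d(H_i,H_j)$ for all $i\neq j$, with equality for consecutive vertices. Then there is a $1$-Lipschitz map from the polygon to $\tilde X$ which takes each side isometrically onto the corresponding geodesic, matching up the horoballs.
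\end{lem}
\begin{proof}
Let $y_i(t)$ and $y'_i(t)$ be the points at depth $t$ in $H_i$ and $H_i'$ on fixed rays to their centres. Then $d(y_i(t),y_j(t))-2t\to d(H_i,H_j)$, and likewise in $\tilde X$. So for suitable $\epsilon_t\to0$, the map $y_i(t)\mapsto y'_i(t-\epsilon_t)$ is $1$-Lipschitz. It extends to $\HH^2$ by the Kirszbraun theorem of Lang-Schroeder \cite{LS}. The distances between consecutive points are preserved up to $o(1)$, so the extensions converge on each side to the required isometry. Take the limit of a subsequence.
\end{proof}

Let $Q$ be an oriented multicurve on $S$ with $\ell_X(p)>0$ for each component $p$, and let $\tau$ be an ideal triangulation of $S\setminus Q$. Send each ideal vertex, in the universal cover, to the attracting fixed point of the corresponding lift of $Q$. Lemma \ref{polygon} applies to every triangle, since the three distances between horoballs at the vertices of a triangle in $\HH^2$ can be prescribed arbitrarily. Choose the maps equivariantly, and glue the triangles so that the maps agree on the edges.

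The stabiliser of a vertex shifts the horocycles in the fan around it by the same amount as it shifts the horospheres in $\tilde X$, that is, by $\ell_X(p)$. Therefore the completion of each component of $S\setminus Q$ has closed geodesic boundary, with lengths $\ell_X(p)$. The map extends, and being $1$-Lipschitz it takes the boundary isometrically to the closed geodesics of $X$. Gluing along $Q$ so that the maps agree, we obtain a hyperbolic metric $\sigma$ on $S$ and a $1$-Lipschitz map $g:(S,\sigma)\to X$ inducing the given isomorphism. It is geodesic on $Q$ and on the edges of $\tau$, which spiral towards $Q$. We call $(\sigma,g)$ a \emph{pleated surface} for $(Q,\tau)$.

\begin{lem}\label{flip}
Let $\sigma,\sigma'$ come from pleated surfaces for $(Q,\tau)$ and $(Q,\tau')$, and let $Y$ be a component of $S\setminus Q$. Then their restrictions to $Y$ are joined by a continuous path of hyperbolic structures with geodesic boundary. Each of these admits a $1$-Lipschitz map to $X$, in the given homotopy class, taking the boundary isometrically to closed geodesics.
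\end{lem}
\begin{proof}
By Hatcher \cite{Hat}, we may assume that $\tau$ and $\tau'$ differ on $Y$ by a flip in one quadrilateral. Choose horoballs $H'_1,\dots,H'_4$ at the images of its vertices. We get two ideal quadrilaterals in $\HH^2$ with horoballs, which have the same four distances along the sides. Since the maps are $1$-Lipschitz, both satisfy $d(H_1,H_3)\ge d(H'_1,H'_3)$ and $d(H_2,H_4)\ge d(H'_2,H'_4)$. When the distances along the sides are fixed, such a quadrilateral is determined by $d(H_1,H_3)$, and $d(H_1,H_3)+d(H_2,H_4)$ is constant by the Ptolemy relation \cite{Pe}. So both inequalities persist when we interpolate $d(H_1,H_3)$ linearly. Apply Lemma \ref{polygon} to the intermediate quadrilaterals and glue as before.
\end{proof}

In the next two propositions, $Y$ is a component of the complement of a non-empty multicurve in $S$, other than a pair of pants, and $\partial Y$ is the multicurve forming its frontier. We assume that $0<\ell_X(p)\le L$ for every component $p$ of $\partial Y$.

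\begin{prop}\label{efficiency}
Let $c$ be a simple closed curve crossing $\partial Y$ with $\ell_X(c)\le L$. Let $(\sigma,g)$ be a pleated surface for $\partial Y$ and a triangulation containing the arcs of $c\setminus\partial Y$. Then $Y$ contains a non-peripheral simple closed curve $b$ such that both $\ell_\sigma(b)$ and $d_Y(b,c)$ are bounded.
\end{prop}
\begin{proof}
By Bers' theorem, $Y$ contains a non-peripheral simple closed geodesic $b$ of bounded length. Put $k=i(c,\partial Y)$. At least $k/2$ arcs of $c$ lie in $Y$. It therefore suffices to bound $i(b,c)/k$, for then one of these arcs meets $b$ a bounded number of times.

A lift of $c$ to $\HH^2$ crosses a sequence of lifts $p_i$ $(i\in\mathbf{Z})$ of $\partial Y$. Let $Y_i$ be the component of the complement of the preimage of $\partial Y$ lying between $p_i$ and $p_{i+1}$. These regions are distinct. Let $l_i\subset Y_i$ be the edge asymptotic to $p_i$ and $p_{i+1}$. The lines $l_1,\dots,l_k$ cross the lifts of $b$ exactly $i(b,c)$ times in total.

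Let $\Theta$ be the set of points of $\HH^2$ lying over the $\eta$-thick part and at distance at least $\eta$ from the preimage of $\partial Y$. By the collar lemma we can choose $\eta$, bounded away from $0$, so that the $\eta$-neighbourhood of $\partial Y$ is a union of disjoint collars and each of the above crossings contributes at least $\eta$ to the length of $\Theta\cap(l_1\cup\dots\cup l_k)$. So we need only bound this length by a multiple of $k$. By $(*)$, the image $g(\Theta)$ lies over the $\epsilon$-thick part of $X$. Fix $\delta>0$ smaller than $\epsilon/10$, $1/10$ and $\frac12\tanh\eta$.

\medskip\noindent\emph{Claim. For $i\ne j$, the set $J$ of points $y\in l_i\cap\Theta$ with $d(g(y),g(l_j))\le2\delta$ has bounded length.}
\medskip

For $y\in J$, choose $z\in l_j$ with $d(g(y),g(z))\le2\delta$. Then $z$ lies over the $\epsilon/2$-thick part of $\sigma$. The thick part containing the projections of all these points can be covered, after cutting along $\partial Y$, by a bounded number of convex sets of diameter at most $\delta$. So if $J$ is long, there are two such pairs $(y,z)$, $(y',z')$ with $d(y,y')\ge1$, and elements $h,h'\in\pi_1(S)$ preserving $Y_i$ and $Y_j$ respectively, such that $d(hy,y')\le\delta$ and $d(h'z,z')\le\delta$. Then $d(hg(y),h'g(y))\le6\delta<2\epsilon$, whence $h=h'$.

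Since $h$ preserves both $Y_i$ and $Y_j$, it preserves the line $p\in\{p_i,p_{i+1}\}$ which separates them. Thus $|d(y,p)-d(y',p)|\le\delta$. Both distances are at least $\eta$, so $\log\sinh d(\cdot,p)$ differs by at most $\delta\coth\eta<1$ at $y$ and $y'$. But $l_i$ is asymptotic to $p$, so this function varies at unit speed along $l_i$. This contradiction proves the claim.

Now let $\zeta\in\partial\tilde X$ be a fixed point of $c$. By discreteness it is not an endpoint of any $g(l_i)$. For each $i$, span an ideal triangle on $\zeta$ and $g(l_i)$ by Lemma \ref{polygon}, equivariantly under $c$, and glue these triangles into a fan around $\zeta$. As before, $c$ acts on the fan with translation length $\ell_X(c)$. The closure $\tilde A$ of the fan is a convex region of $\HH^2$. It is bounded by lines which we identify with the $l_i$, and by the axis of $c$ if $\ell_X(c)>0$. The quotient $A=\tilde A/\langle c\rangle$ has area $\pi k$, and there is a $1$-Lipschitz map $\tilde A\to\tilde X$ agreeing with $g$ on each $l_i$.

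We divide the points of $\Theta\cap\bigcup l_i$, modulo $c$, into three classes, measuring distances in $\tilde A$.

First consider the points farther than $2\delta$ from every other boundary line. The perpendicular segments of length $\delta$ issuing from them are disjoint. So these points have total length at most $\pi k/\delta$.

Next consider the points within $2\delta$ of the axis. The orthogonal projections of distinct $l_i$ to the axis have disjoint interiors, and on these points the projection divides length by at most $\cosh^22\delta\le2$. So they have total length at most $2L$.

Each remaining point lies on some $l_i$ within $2\delta$ of some other $l_j$. Modulo $c$, there are $k$ asymptotic pairs $\{l_i,l_j\}$. Every other pair within $2\delta$ gives a closed geodesic of length at most $4\delta$ in the double of $A$, and there are at most $3k/2$ of these by the collar lemma. By the claim, each pair contributes a bounded length. This completes the proof.
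\end{proof}

\begin{prop}\label{projection}
Let $c,c'$ be simple closed curves crossing $\partial Y$, with $\ell_X(c)\le L$ and $\ell_X(c')\le L$. If $\ell_X(p)\ge\eta_0>0$ for some component $p$ of $\partial Y$, then $d_Y(c,c')$ is bounded.
\end{prop}
\begin{proof}
Take $\sigma,b$ and $\sigma',b'$ from Proposition \ref{efficiency}, and join $\sigma$ to $\sigma'$ on $Y$ by the path $\sigma_t$ of Lemma \ref{flip}. Fix a boundary component of $Y$ corresponding to $p$. An embedded collar of it has bounded width, because the area of $Y$ is bounded and $\ell_X(p)\ge\eta_0$. The other boundary components have bounded length. Hence each $\sigma_t$ has an essential simple arc from this component to itself of length less than a bounded constant $C$.

Such an arc is mapped to a path of length less than $C$ from the closed geodesic $p^*\subset X$ to itself. Non-isotopic arcs give distinct double cosets of $\langle p\rangle$ in $\pi_1(S)$. By $(*)$ the injectivity radius along $p^*$ is bounded below, so by volume comparison only boundedly many double cosets are represented by such paths. Thus only boundedly many arcs are shorter than $C$ for some $t$, and each is so on an open set of parameters. By the collar lemma on the double of $Y$, two arcs which are shorter than $C$ for the same $t$ have bounded intersection number. The same holds for such an arc and $b$ or $b'$ at the ends of the path. Since the interval is connected, $d_Y(b,b')$ is bounded, and so is $d_Y(c,c')$.
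\end{proof}

\section{Compact cores and branched covers}
A \emph{meridian} of a compact 3-manifold is an essential simple closed curve on the boundary which is null-homotopic in the manifold.

\begin{lem}\label{homology}
Let $M'$ be a compact hyperbolisable 3-manifold, and $K$ a compact 3-submanifold whose inclusion is a homotopy equivalence and which meets $\partial M'$ in a possibly empty essential subsurface. Let $W$ be the closure of a component of $M'\setminus K$, and put $F=W\cap K$ and $F'=W\cap\partial M'$.
\begin{enumerate}
\item The inclusions of $F$ and $F'$ into $W$ are homology equivalences. If $F$ and $F'$ are closed surfaces, they are $\pi_1$-injective in $W$.
\item If $F'$ contains no meridian of $M'$, then $W$ deformation retracts to $F$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Excision gives $H_*(W,F)=0$, and duality gives $H_*(W,F')=0$. The second assertion follows from Stallings' theorem on lower central series \cite{St}, since orientable surface groups are residually nilpotent.

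(2) Let $\tilde W$ be a component of the preimage of $W$ in the universal cover of $M'$, and let $\tilde F,\tilde F'\subset\tilde W$ be the preimages of $F,F'$. Excision gives $H_*(\tilde W,\tilde F)=0$. The cellular chain complex of this pair is then contractible over the group ring of the stabiliser of $\tilde W$. So Poincar\'e-Lefschetz duality with coefficients in this ring gives $H_*(\tilde W,\tilde F')=0$. By the loop theorem $\tilde F'$ is simply connected. Hence $\tilde F$ is a connected surface with $H_1(\tilde F)=0$, and is simply connected too. By van Kampen's theorem $\tilde W$ is simply connected. Thus $F\to W$ is a homotopy equivalence.
\end{proof}

Suppose that a compact core $K'$ contains a standard core $K$ in its interior. By (1), each component of $\partial K'$ is incompressible in the product $\partial K\times(0,\infty)$, and so is isotopic to a level surface \cite{Wa}. Hence $K'$ is standard and the region between $K$ and $K'$ is a product. In particular any two standard cores are isotopic.

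Now fix a marked manifold $(N,f)$. By Canary \cite[\S5]{Ca2}, there are a standard core $K_0\supset f(M)$ and a finite cyclic cover $\hat N\to N$, branched along a null-homologous link in $K_0$, with the following properties. The cover is trivial outside $K_0$. The preimage $\hat K_0$ of $K_0$ has incompressible boundary. Finally, $\hat N$ has a complete metric of pinched negative curvature which agrees outside $\hat K_0$ with the lifted metric.

Fix a standard core $K_1$ containing $K_0$ in its interior. For an embedding $\phi$ of $K_1$ into a hyperbolic manifold $N'$, let $\|\phi\|$ be the $C^2$ distance on $K_1$ between the pulled-back metric and the metric of $N$. Suppose that $\phi$ is a homotopy equivalence and $\|\phi\|\le2\delta_1$. Attach copies of $N'\setminus\phi(K_1)$ to $\hat K_1$, and interpolate the metrics over $K_1\setminus K_0$. If $\delta_1>0$ is small enough, we obtain a complete manifold $X(\phi)$ with uniformly pinched negative curvature. It has a uniformly Lipschitz branched covering map to $N'$, which is locally isometric outside $\hat K_1$.

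By Lemma \ref{homology}, the boundary components of $K_1$ and those of the compactification of $N'$ lift to $\pi_1$-injective surfaces in $X(\phi)$ and in its compactification. The results of \S3 apply to the corresponding covers of $X(\phi)$ after all metrics are multiplied by one fixed constant. As this affects only the values of constants, we shall not mention it again.

We shall also take $\delta_1$ so small that the following holds.

\medskip\noindent
$(\ddagger)$ \emph{Let $\phi:K_1\to N$ be an orientation-preserving immersion homotopic to the inclusion, whose pulled-back metric is $2\delta_1$-close in $C^1$ to that of $N$. Then $\phi f$ is an embedding isotopic to $f$.}
\medskip

This is possible because, as $\delta_1\to0$, such maps subconverge in $C^1$ to a local isometry. Its lift commutes with a non-elementary group, so it is the inclusion.

A meridian $m$ of the compactification of $N'$ is represented in $X(\phi)$ by a closed geodesic which meets $\hat K_1$. Indeed, a closed geodesic missing $\hat K_1$ would project to a null-homotopic closed geodesic in $N'$. If $m$ were parabolic, it would be homotopic to very short loops far from $\hat K_1$. Their projections would contract in small balls, which lift to $X(\phi)$, contradicting $\pi_1$-injectivity.

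A compact core need not be standard when the boundary is compressible. The next proposition shows that this does not happen for cores coming from a strong limit. For limits without cusps, compare Canary-Minsky \cite{CM}.

\begin{prop}\label{standard}
Suppose that $\rho_n$ converges strongly to the holonomy of $(N,f)$, with approximate isometries $\phi_n:N\dashrightarrow N_n$. Then $\phi_nf$ is a marking of $N_n$ for all large $n$.
\end{prop}
\begin{proof}
Let $X_n=X(\phi_n|K_1)$. Choose $\epsilon$ smaller than the two-dimensional Margulis constant and than the injectivity radius of every $X_n$ on $\hat K_1$. Let $D$ bound the diameters of the components of the $\epsilon$-thick part of any hyperbolic structure on $\partial_0M$. Take a standard core $K\subset N$ containing the $(D+1)$-neighbourhood of $K_1$. It suffices to show that $\phi_n(K)$ is standard for large $n$.

Let $M'$ be the compactification of $N_n$, and $W$ the closure of a component of $M'\setminus\phi_n(K)$. By Lemma \ref{homology}, $\partial W$ consists of two incompressible surfaces $S\subset\phi_n(\partial K)$ and $S'\subset\partial M'$ of the same genus. Also, $W$ is irreducible. Let $V$ be the union of those $I$-bundle components of the characteristic submanifold of $W$ which have negative Euler characteristic and meet both $S$ and $S'$. These are products. By the enclosing property \cite{JS}, every connected essential subsurface of $S'$ with negative Euler characteristic which is homotopic in $W$ into $S$ is homotopic in $S'$ into $V\cap S'$.

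Suppose that $S'\setminus V$ contains no meridian. Applying Lemma \ref{homology} to $\phi_n(K)\cup V$, we see that $W$ deformation retracts to $S\cup V$, and so to $S$. Then $W$ is a product by \cite[Theorem 10.2]{He}, as required.

Suppose instead that $S'\setminus V$ contains a meridian $m$. Take a pleated surface $g:(S',\sigma)\to X_n$ for the multicurve $m$. There is a point $y\in m$ with $g(y)\in\hat K_1$. The injectivity radius of $\sigma$ at $y$ exceeds $\epsilon$, so $m$ is longer than $2\epsilon$. Let $R$ be the component of the $\epsilon$-thick part containing $y$. The geodesic $m$ meets $R$ and is not the core of a thin collar. Hence it has non-zero intersection number with some closed curve in $R$.

On the other hand, $g(R)$ lies within $D$ of $\hat K_1$, and so in $\hat K$. Consider the splitting of $\pi_1(X_n)$ along $\partial\hat K$. The group $\pi_1(R)$ fixes a vertex of the Bass-Serre tree corresponding to $W$ and a vertex corresponding to $\hat K$. So it fixes an edge at the former, which means that $R$ is homotopic in $W$ into $S$. Then $R$ is homotopic into $V\cap S'$, which is disjoint from $m$. This is a contradiction.
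\end{proof}

Let $x_n\in\T$, and write $(N_n,f_n)$ for the corresponding marked manifolds. We say that $\{x_n\}$ is \emph{controlled} if there are embeddings $\phi_n:K_1\to N_n$ with $\|\phi_n\|\le2\delta_1$ and $\phi_nf$ isotopic to $f_n$. In this case we normalise the holonomies $\rho_n$ using a base frame in $\phi_n(K_1)$, so that they form a bounded sequence. Fix $D_1\ge2$ so large that, for all $n$, the $D_1$-neighbourhood $\cC_n$ of the convex core contains the $1$-neighbourhood of $\phi_n(K_1)$.

\begin{lem}\label{lipschitz}
For a controlled sequence, the nearest point retractions $r_n$ from the conformal boundaries, with their hyperbolic metrics, to $\partial\cC_n$ are uniformly Lipschitz.
\end{lem}
\begin{proof}
It is enough to bound the moduli of the round annuli which separate the limit set $\Lambda_n$; see \cite{Ca1, BC}. If there is no bound, then along a subsequence there are points $y_n$ in the convex hulls from which $\Lambda_n$ is seen to converge to two points. The plane through $y_n$ orthogonal to the axis of the annulus cuts the $D_1$-neighbourhood of the hull in a disc of bounded diameter. The boundary of this disc projects to an essential loop on $\partial\cC_n$. The distance from the projection of $y_n$ to $\phi_n(K_1)$ tends to $\infty$, since algebraic limits of $\{\rho_n\}$ are non-elementary. So this loop is null-homotopic in $N_n\setminus\phi_n(K_1)$. This contradicts the incompressibility of $\partial\cC_n$ there.
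\end{proof}

In particular, curves of bounded length in $x_n$ have bounded length in $X(\phi_n)$.

\section{Continuity theorem}
\begin{thm}\label{continuity}
Let $x_n\in\T$, and suppose that the marked manifolds $(N_n,f_n)$ converge to a marked manifold $(N,f)$ with end invariant $\nu$. Then $x_n\to\nu$.
\end{thm}

The sequence is controlled by the approximate isometries $\phi_n$, and we use the notation of \S4. Let $\rho$ be the holonomy of $(N,f)$.

\begin{proof}[Proof of condition (a)]
Let $Y$ be a finite piece. Represent a closed curve $\gamma\subset Y$ by a loop in the conformal boundary of $N$, and lift it to a path from $z$ to $\rho(h)z$ in the domain of discontinuity. The limit sets converge by Theorem \ref{limitset}. So, for large $n$, this path, slightly modified to end at $\rho_n(h)z$, defines a loop $\gamma_n$ in the conformal boundary of $N_n$. The convex hulls also converge. Hence $r_n(\gamma_n)$ is close to the image under $\phi_n$ of the corresponding loop in $N\setminus K_1$, and $\gamma_n$ represents $\gamma$ with respect to $f_n$. By the Schwarz lemma,
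\[
\limsup_{n\to\infty}\ell_{x_n}(\gamma)\le\ell_\nu(\gamma).
\]
Thus the boundary lengths of $Y$ tend to $0$, and the restrictions of $x_n$ to $Y$ subconverge to a structure of finite area in which no curve is longer than in $\nu_Y$. Such a structure equals $\nu_Y$ by \cite[Theorem 3.1]{Th2}.
\end{proof}

Now let $Y$ be a degenerate piece, lying on a component $S$ of $\partial_0M$. By Canary \cite{Ca2}, there are $1$-Lipschitz maps from finite-area hyperbolic structures on $Y$ into $N$ which exit the corresponding end and are homotopic to $Y$ within this end and its cusps. On each of them, choose a non-peripheral simple loop of bounded length through the thick part. Applying $(*)$ in $\hat N$, we obtain simple closed curves $a_j\ra\lambda_Y$ represented by loops $a'_j$ which exit the end, have uniformly bounded length, and lie in the $\epsilon$-thick part for a fixed small $\epsilon$. For large $j$ they lie in the convex core.

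Choose the product structure $S\times[0,\infty)$ outside $K_1$ so that $\partial Y\times[0,\infty)$ runs out of the cusps. The distance from $a'_j$ to $K_1\cup(\partial Y\times[0,\infty))$ tends to $\infty$. Hence, for each $D$ and all large $j$, the $D$-neighbourhood of $a'_j$ lies in $Y\times(0,\infty)$.

Let $c_n$ be a curve of $B(x_n)$ meeting the interior of $Y$. Fix a finite family of non-peripheral simple closed curves filling $Y$, and let $w_n\ge1$ be its total intersection number with $c_n$. The following is a relative form of Bonahon's intersection number lemma \cite{Bo}; compare \cite{AL}.

\begin{lem}\label{intersection}
There is a constant $C$ such that, for each large $j$, we have $i(a_j,c_n)\le Cw_n$ for all sufficiently large $n$.
\end{lem}
\begin{proof}
We work in the cover $X_n$ of $X(\phi_n)$ corresponding to $\pi_1(S)$. It contains an isometric copy $E_n=S\times[0,\infty)$ of the end of $N_n$ facing $S$. We take $j$ large and then $n$ large, and regard $a_j'$ as a loop in $E_n$ by means of $\phi_n$. Its $\epsilon/4$-neighbourhood $\cN$ lies in the interior of $\cC_n$, and the injectivity radius on $\cN$ is at least $2\epsilon/3$. The constants below depend on neither $j$ nor $n$.

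\emph{Step 1: a surface avoiding $\cN$.} For a lift $p$ of a component of $\partial Y$, let $U_p\subset\tilde X_n$ be the set of points moved at most $\epsilon/2$ by a generator of its stabiliser. This set is convex, and its projection misses $\cN$. Since $\ell_{X_n}(p)$ is positive and tends to $0$, it is a neighbourhood of the axis.

Let $Y_0$ be the compact surface obtained by removing collars of $\partial Y$ from $Y$, and fix a triangulation of $Y_0$. The curves of $\partial Y$ are parabolic in the limit. So we can choose maps $h_n:Y_0\to X_n$, geodesic on the edges, which send the lifted boundary lines into the corresponding $U_p$ and are homotopic to the inclusion within a bounded distance of $S\times\{0\}$. On the components of $S\setminus\partial Y$ other than $Y$, let $h_n$ be a pleated surface for $\partial Y$ and a triangulation containing the arcs of $c_n$. Extend $h_n$ equivariantly over the collars, with values in the sets $U_p$. We obtain $h_n:S\to X_n$, together with a homotopy $H$ to the inclusion whose restriction to $Y_0\times I$ misses $\cN$.

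The image $h_n(S)$ misses $\cN$. Otherwise $\cN$ would contain the image of a point in the $2\epsilon/3$-thick part of the pleated surface, lying in a component $Z\ne Y$ of $S\setminus\partial Y$. As $\partial Y$ is very short, the component of the thick part containing this point lies in $Z$. It has bounded diameter, so it is mapped into the copy of $Y\times(0,\infty)$. A non-cyclic subgroup of $\pi_1(Z)$ would then be conjugate into $\pi_1(Y)$, which is impossible.

\emph{Step 2: an annulus of small area.} The curve $c_n$ has at most $w_n$ arcs in $Y_0$, and its part in $Y_0$ is homotopic to edge paths with $O(w_n)$ edges in total. Each arc in another component is homotopic to a segment of an edge of the pleated surface, which is mapped to a geodesic segment with endpoints in two of the sets $U_p$. Each remaining portion lies in some $U_p$ and can be straightened there. Hence $h_n(c_n)$ is homotopic, outside $\cN$, to a closed geodesic polygon with $O(w_n)$ sides.

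By Lemma \ref{lipschitz}, $c_n$ is also represented by a loop $t_n\subset\partial\cC_n$ of bounded length. Cone off a lift of the polygon and a lift of $t_n$ from one point of the latter. A geodesic cone has area at most $\pi$ over a geodesic segment, and at most the length of the base over any path. So we obtain a singular annulus $A$ from the polygon to $t_n$ with area $O(w_n)$.

\emph{Step 3: counting intersections.} Let $\alpha\subset\cN$ be an embedded loop, homotopic in $\cN$ to $a'_j$ and in general position. We claim that $A$ meets $\alpha$ at least $i(a_j,c_n)$ times. Form a second annulus $A_0$ with the same boundary as $A$ from the following parts:
\begin{itemize}
\item the homotopy from the polygon to $h_n(c_n)$;
\item the annulus $H(c_n\times I)$;
\item the vertical annulus $c_n\times[0,T]\subset E_n$, with $T$ large;
\item a homotopy from $c_n\times\{T\}$ to $t_n$ outside the interior of $\cC_n$.
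\end{itemize}
Lift $A$ and $A_0$ to the cover with fundamental group $\langle c_n\rangle$. Its second homology vanishes, so they have the same algebraic intersection number with each component of the preimage of $\alpha$.

The first and last parts of $A_0$ miss $\alpha$. After a small perturbation of $H$, the set $H^{-1}(\alpha)$ is a union of circles in the interior of $(S\setminus Y_0)\times I$. Each of them represents a power of $a_j$. As $a_j$ is non-peripheral in $Y$, each is null-homotopic. Their lifts are therefore null-homotopic circles, and the second part contributes $0$ to every algebraic intersection number. The vertical part contributes $\pm1$ for each lift of $a_j$ crossing the annular cover of $S$, and there are $i(a_j,c_n)$ of these. This proves the claim.

Finally, divide $a'_j$ into a bounded number of arcs shorter than $\epsilon/100$. Move the division points independently and uniformly in balls of radius $\epsilon/100$, and join them by geodesics to get $\alpha$. Since the injectivity radius is bounded below on $\cN$, each point of this random loop is distributed with bounded density. By the area formula, the expected number of intersections with $A$ is at most a constant times the area of $A$. The lemma follows.
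\end{proof}

\begin{proof}[Proof of condition (b)]
Double $Y_0$ along its boundary, and let $\hat c_n$ be the double of $c_n\cap Y_0$. If $Y=S$, put $\hat c_n=c_n$. The length of $\hat c_n$ in a fixed metric is $O(w_n)$. So any subsequence of $\hat c_n/w_n$ subconverges to a measured lamination $\mu$. Its total intersection number with our filling family is $1$, so it meets the interior of $Y$. By Lemma \ref{intersection}, $i(a_j,\mu)\le C$ for all large $j$.

The lengths $|a_j|$ in the fixed metric tend to $\infty$, and $a_j/|a_j|$ subconverges to a measured lamination supported on $\lambda_Y$. This has zero intersection number with $\mu$. Hence the support of $\mu$ does not cross $\lambda_Y$, and so contains it. Thus $\hat c_n\ra\lambda_Y$. The curves $c_n$ have the same projections to $Y$, so $c_n\ra\lambda_Y$, and $B(x_n)\ra\lambda_Y$.
\end{proof}

Combining Theorem \ref{known}(3), Proposition \ref{standard} and Theorem \ref{continuity}, we obtain the following.

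\begin{cor}\label{one}
For each marked manifold $(N,f)$ with end invariant $\nu$, there is a sequence $x_n\to\nu$ in $\T$ whose marked manifolds converge to $(N,f)$.
\end{cor}

\section{Convergence theorem}
The purpose of this section is to prove the converse for sequences in $\T$.

\begin{thm}\label{converge}
If $x_n\in\T$ converges to $\nu\in\E(M)$, then $\rho_{x_n}$ converges strongly to $\rho_\nu$.
\end{thm}

Fix a marked manifold $(N,f)$ with end invariant $\nu$, and take $K_1$ and $\delta_1$ as in \S4. We first treat controlled sequences.

\begin{prop}\label{controlled}
If $x_n\to\nu$ and $\{x_n\}$ is controlled, then the marked manifolds $(N_n,f_n)$ converge to $(N,f)$.
\end{prop}
\begin{proof}
It suffices to prove this for some subsequence of any given subsequence, so we pass to subsequences freely. We may assume that $\rho_n$ converges algebraically to a faithful discrete representation $\rho'$, and that the limit sets $\Lambda_n$ converge to a compact set $\Lambda_\infty$. This set is invariant under $\Gamma'=\rho'(G)$ and contains its limit set. Let $N'=\HH^3/\Gamma'$, and let $\Omega'$ be the domain of discontinuity of $\Gamma'$.

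When we work on a component $S$ of $\partial_0M$, we denote by $X_n$ the corresponding cover of $X(\phi_n)$. Each fixed curve on $S$ has bounded length in $X_n$. By the pared condition, the curves of $P$ are loxodromic for $\rho_n$, so their lengths in $X_n$ are positive.

\emph{Step 1: every curve $p$ of $P$ is parabolic for $\rho'$.} If $\ell_{x_n}(p)\to0$, this follows from Lemma \ref{lipschitz}. Otherwise we may assume that $\ell_{x_n}(p)$ is bounded away from $0$, and then $p$ borders a degenerate piece $Y$. There is a simple closed curve $c_n$ crossing $p$ with bounded length in $x_n$: either a curve of $B(x_n)$ crosses $p$, or $p$ belongs to $B(x_n)$ and we take a shortest transversal. By $(\dagger)$ we have $c_n\ra\lambda_Y$. So $d_Y(c_0,c_n)\to\infty$ for a fixed curve $c_0$ crossing $p$. Both $c_0$ and $c_n$ have bounded length in $X_n$. By Proposition \ref{projection}, $\ell_{X_n}(p)\to0$, and hence the length of $p$ in $N_n$ tends to $0$.

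\emph{Step 2: the degenerate pieces give distinct geometrically infinite ends of $N'$.} Let $Y$ be degenerate, and let $c_n$ be a curve of $B(x_n)$ meeting its interior. If $c_n$ crosses $\partial Y$, let $b_n$ be the curve given by Proposition \ref{efficiency}; otherwise let $b_n=c_n$. Then $b_n\subset Y$ has bounded length in $X_n$, hence in $N_n$, and $b_n\ra\lambda_Y$.

Suppose that a pleated surface $h:Y\to N'$ realises $\lambda_Y$, and give $Y$ its metric. The geodesics $b_n$ subconverge to a compact lamination $\lambda'$. This is the union of $\lambda_Y$ and finitely many leaves which are asymptotic to leaves of $\lambda_Y$ at both ends. The lift $\tilde h$ sends each half of such a leaf to a path asymptotic to a geodesic ray. If the two rays had the same endpoint, then points arbitrarily far apart on the leaf would be within bounded distance in the universal cover of $M$; that is, the leaf would be homoclinic. By Otal \cite{Ot} (see \cite[\S2]{Oh2}), a lamination in the Masur domain has no extension with a homoclinic leaf. Therefore $\tilde h$ sends all leaves of $\lambda'$ to uniform quasi-geodesics.

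Approximate $\tilde h$, over a compact part of $Y$, by $\rho_n$-equivariant maps. For any fixed $T$ and large $n$, each segment of $b_n$ of length $T$ is close to a leaf of $\lambda'$. By the local-to-global principle, the lifts of $b_n$ are mapped to uniform quasi-geodesics. The length of $b_n$ on $Y$ tends to $\infty$, so its length in $N_n$ does too. This is a contradiction.

Thus $\lambda_Y$ is unrealised. By Step 1 and Theorem \ref{nonreal}, $Y$ is homotopic to a homeomorphism onto a free side facing a geometrically infinite end. Suppose that two pieces $Y\neq Y'$ give the same end. Then there is a homeomorphism $Y\to Y'$, homotopic in $M$ to the inclusion, which takes $\lambda_Y$ to $\lambda_{Y'}$. By the pared condition, the homotopy gives a map of degree one from $Y\times I$ to $M$, up to sign. So $\pi_1(Y)$ surjects onto $\pi_1(M)$. As $Y'$ is homeomorphic to $Y$, the pared manifold is the product $Y\times I$, with the same lamination on both sides. This is excluded by Theorem \ref{known}(2).

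\emph{Step 3: the finite pieces give distinct components of $\Omega'/\Gamma'$, whose preimages miss $\Lambda_\infty$.} We use a normal family argument, as in Abikoff \cite{Ab1}. Let $Y\subset S$ be finite. Normalise the Fuchsian holonomy $j_n$ of $x_n$ on $S$ so that its restriction to $\pi_1(Y)$ converges to the holonomy $j$ of $\nu_Y$. Let $u_n$ be the universal covering map from $\HH^2$ onto a component of the domain of discontinuity of $\rho_n$ satisfying $u_nj_n(\gamma)=\rho_n(\gamma)u_n$. By Montel's theorem, $u_n$ subconverges to a holomorphic map $u$ with $uj(\gamma)=\rho'(\gamma)u$ for $\gamma\in\pi_1(Y)$.

The image of $\pi_1(Y)$ in $G$ is non-abelian, since it corresponds to the stabiliser of a component of the domain of discontinuity of $\rho_\nu$. So $u$ is not constant. By Hurwitz's theorem its image misses $\Lambda_\infty$. Thus $u$ induces a holomorphic map $(Y,\nu_Y)\to\Omega'/\Gamma'$.

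Together these maps are injective on the disjoint union of the finite pieces. Indeed, suppose that $u(z)=\rho'(h)u'(z')$, where $u'$ is the map for a finite piece $Y'$. By Hurwitz's theorem, $u_n(z_n)=\rho_n(h)u'_n(z')$ for some $z_n\to z$. So $z_n$ and $z'$ represent the same point of $(\partial_0M,x_n)$. The finite pieces, realised with geodesic boundary in $x_n$, have disjoint embedded interiors which converge geometrically to the $\nu_Y$. Hence $Y=Y'$, and $z$ and $z'$ represent the same point of it.

By Ahlfors' finiteness theorem, the image of $Y$ is a component of $\Omega'/\Gamma'$ with finitely many points removed. A loop around a removed point would be a curve of $P$ with trivial holonomy. So no point is removed, and the assertion follows.

\emph{Step 4: the convergence is strong.} The free sides of a relative compact core of $N'$ have negative Euler characteristics, whose sum is $2\chi(M)$. The pieces of $\nu$ have the same sum. So Steps 2 and 3 account for all the ends. In particular $\Omega'$ is disjoint from $\Lambda_\infty$, and $\Lambda_\infty$ is the limit set of $\Gamma'$. By Theorem \ref{limitset}, $\rho_n$ converges strongly to $\rho'$. Let $\psi_n:N'\dashrightarrow N_n$ be approximate isometries.

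\emph{Step 5: identification of the limit.} The maps $\psi_n^{-1}\phi_n$ subconverge in $C^2$ to an immersion $\phi:K_1\to N'$, which is injective on the interior. Put $f'=\phi f$. For large $n$, the embedding $\psi_nf'$ is isotopic to $\phi_nf$, and so to $f_n$. Let $K'$ be a standard core of $N'$ containing $f'(M)$ in its interior. The core $\psi_n(K')$ contains the standard core $\psi_nf'(M)$, so the region between them is a product. Hence $f'(M)$ is standard, and $(N_n,f_n)$ converges to the marked manifold $(N',f')$.

By Theorem \ref{continuity} and Lemma \ref{surface}(1), the end invariant of $(N',f')$ is $\nu$. By Theorem \ref{known}(1), we may identify $N'$ with $N$ so that $\phi$ is homotopic to the inclusion. Then $f'$ is isotopic to $f$ by $(\ddagger)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converge}]
For $x\in\T$, let $\Delta(x)$ be the minimum of $2\delta_1$ and the infimum of $\|\phi\|$ over the embeddings $\phi:K_1\to N_x$ with $\phi f$ isotopic to $f_x$. The function $\Delta$ is continuous, because nearby points of $\T$ are related by diffeomorphisms which change the metric little in $C^2$. Proposition \ref{controlled} shows that if $y_n\to\nu$ and $\Delta(y_n)\le\delta_1$, then $\Delta(y_n)\to0$.

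By Corollary \ref{one}, there is a sequence $x_n'\to\nu$ with $\Delta(x'_n)\to0$. Join $x'_n$ to $x_n$ by the paths of Lemma \ref{surface}(3). Suppose that $\Delta(x_n)>\delta_1$ for infinitely many $n$. Then infinitely many of the paths contain a point $y_n$ with $\Delta(y_n)=\delta_1$. These points converge to $\nu$, so $\Delta(y_n)\to0$, which is absurd. Hence $\{x_n\}$ is controlled for large $n$, and Proposition \ref{controlled} completes the proof.
\end{proof}

\section{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\nu_n\to\nu$. By Corollary \ref{one}, for each $n$ there are $x_{n,k}\in\T$ such that $x_{n,k}\to\nu_n$ and $\rho_{x_{n,k}}\to\rho_{\nu_n}$ strongly as $k\to\infty$. Choose $k(n)$ so large that Lemma \ref{surface}(2) applies and the distance from $\rho_{x_{n,k(n)}}$ to $\rho_{\nu_n}$, in a metric for the strong topology, is less than $1/n$. Then $x_{n,k(n)}\to\nu$. By Theorem \ref{converge}, $\rho_{x_{n,k(n)}}$ converges strongly to $\rho_\nu$, and therefore so does $\rho_{\nu_n}$.

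Conversely, suppose that $\rho_n\to\rho_\nu$ strongly. Let $(N,f)$ have end invariant $\nu$, and let $\phi_n$ be approximate isometries. By Proposition \ref{standard}, $f_n=\phi_nf$ is a marking of $N_{\rho_n}$ for large $n$. Let $\nu_n$ be its end invariant, so that $\rho_n=\rho_{\nu_n}$. Apply Corollary \ref{one} to $(N_{\rho_n},f_n)$ to obtain $x_{n,k}\to\nu_n$. Composing approximate isometries, we see that the marked manifolds of $x_{n,k(n)}$ converge to $(N,f)$ whenever $k(n)$ grows fast enough. By Theorem \ref{continuity}, $x_{n,k(n)}\to\nu$. By Lemma \ref{surface}(2), $\nu_n\to\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{path}]
If $\Gamma$ has finite covolume, take the constant path. Otherwise let $\Gamma_0$ be a torsion-free normal subgroup of finite index. By Theorem \ref{known}(3) and Proposition \ref{standard}, a standard core $M$ of $\HH^3/\Gamma_0$ is a manifold of the kind which we have been considering. Let $\nu$ be the end invariant of $\Gamma_0$. Since standard cores are isotopic, the isometries in $F=\Gamma/\Gamma_0$ give homeomorphisms of $M$. These define an action of $F$ on $\T$, and they preserve $\nu$.

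We shall construct a path of fixed points of $F$ converging to $\nu$. By Kerckhoff \cite{Ke}, $F$ fixes a point $x_*\in\T$, and also a point in the Teichm\"uller space of the union of the degenerate pieces. Starting from the latter, move each degenerate piece along the Teichm\"uller ray determined by an $F$-invariant transverse measure on $\bigcup\lambda_Y$. The shortest curves along this ray converge to $\lambda_Y$ \cite{Kl}. Keeping the structures $\nu_Y$ on the finite pieces, we obtain a path $y_s$, $0\le s<\infty$, of fixed points of $F$ in the augmented Teichm\"uller space.

The Weil-Petersson geodesic from $y_s$ to $x_*$ is unique, depends continuously on $s$, and lies in $\T$ except possibly for the point $y_s$ \cite{Wo}. So it is fixed pointwise by $F$. Choose $x_s\in\T$ on it, continuously in $s$ and sufficiently close to $y_s$. Then $x_s\to\nu$ as $s\to\infty$. By Theorem \ref{converge}, suitably normalised representations $\rho_{x_s}$ of $\Gamma_0$ converge strongly to the inclusion.

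Since $x_s$ is fixed by $F$, for each $\gamma\in\Gamma$ there is a unique M\"obius transformation conjugating $\rho_{x_s}(h)$ to $\rho_{x_s}(\gamma h\gamma^{-1})$ for all $h\in\Gamma_0$. This extends $\rho_{x_s}$ to a representation of $\Gamma$. It is discrete because $\Gamma_0$ has finite index, and faithful because $\Gamma_0$ has trivial centraliser. These extensions are quasi-conformally conjugate, since Teichm\"uller maps between fixed points are equivariant. The conjugating transformations depend continuously on the representation of $\Gamma_0$. As there are only finitely many cosets, strong continuity and strong convergence pass from $\Gamma_0$ to $\Gamma$. Reparametrise the path by $[0,1]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
Replacing $G$ by an isomorphic group, we may assume that the point in question is $\rho_\nu$ with $\nu\in\E(M)$. Let $\mathcal{D}$ be the set of minimally parabolic geometrically finite representations, which is dense in both topologies. A sequence in $\mathcal{D}$ converging to $\rho_\nu$ in the topology under consideration converges strongly. For the algebraic topology, this is the theorem of Anderson-Canary \cite{AC} when $\rho_\nu$ is minimally parabolic with non-empty domain of discontinuity. It follows from Theorem \ref{limitset} when the domain is empty.

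By Theorem \ref{main} and Lemma \ref{surface}(3), any two such sequences are eventually joined by paths in $QH(G)$ converging uniformly to $\rho_\nu$. Hence every neighbourhood $U$ of $\rho_\nu$ contains an open neighbourhood $V$ such that $V\cap\mathcal{D}$ lies in a single component of $U\cap QH(G)$. The closure of this component contains $V$. So its union with $V$ is a connected neighbourhood of $\rho_\nu$ contained in $U$.
\end{proof}

\end{document}
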